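\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\ddim}{\operatorname{ddim}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\PG}{\mathcal P_G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cCo}{\mathcal C^{\circ}}
\newcommand{\1}{\mathbf 1}

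\title[Generic Sharp Shift Embedding without Rokhlin Towers]{Generic Sharp Shift Embedding without Rokhlin Towers, and Uniqueness of the Generic Embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{dynamical dimension, mean dimension, comparison, cubical shift, generic embedding, unknotting}

\begin{document}

\begin{abstract}
Gutman and Liu showed that a generic observable embeds a free action of an amenable group $G$ into $([0,1]^m)^G$, provided that the action has the uniform Rokhlin property, comparison, and mean dimension less than $m/2$. We weaken the hypotheses of this theorem and, separately, strengthen its conclusion.

First, generic embedding holds for every minimal action with comparison and dynamical dimension less than $m/2$. The group may be any countably infinite group, and neither freeness nor a Rokhlin property is assumed. For amenable groups, the marker property may replace minimality.

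Second, under the original hypotheses, the generic embedding is unique up to an automorphism of the shift. Moreover, the images of any two distinct points differ on a set of coordinates of upper Banach density at least $m-2\mdim(X,G)$, and this bound is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Which dynamical systems can be reconstructed from finitely many real measurements taken along an orbit? Auslander \cite{Aus} asked whether one measurement suffices for every minimal homeomorphism. Lindenstrauss and Weiss \cite{LW} used Gromov's mean dimension \cite{Gro} to show that it does not. In the other direction, Lindenstrauss \cite{Lin} embedded all minimal systems of mean dimension less than $m/36$ into $([0,1]^m)^{\mathbb Z}$. The true threshold is $m/2$. Below it an embedding exists, by Gutman and Tsukamoto \cite{GT}, and is generic, by Levin \cite{Lev}. At $m/2$ there are counterexamples, due to Lindenstrauss and Tsukamoto \cite{LT}.

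For larger groups, sharp results have usually relied on a decomposition of the space into towers. Gutman, Qiao and Tsukamoto \cite{GQT} treated $\mathbb Z^k$-actions with the marker property. Naryshkin \cite{Nar24} treated free actions of amenable groups that have both Niu's uniform Rokhlin property (URP) \cite{Niu} and Kerr's comparison \cite{Ker}, a combination abbreviated URPC. For $f\in C(X,[0,1]^m)$, let $f^G(x)=(f(gx))_{g\in G}$ be the orbit map, and put
\[
 \mathcal E_m(X,G):=\{f\in C(X,[0,1]^m): f^G\text{ is an embedding}\}.
\]
Gutman and Liu \cite[Theorem~A]{GL} upgraded Naryshkin's existence theorem: for a free action with URPC and $\mdim(X,G)<m/2$, the set $\mathcal E_m(X,G)$ is a dense $G_\delta$.

Without towers, the appropriate invariant is Meyerovitch's \emph{dynamical dimension} $\ddim(X,G)$ \cite{Mey}. It is defined for all countable groups, is at most $m$ for subsystems of $([0,1]^m)^G$, and agrees with mean dimension under URP. Meyerovitch proved that $\ddim(X,G)<m/2$ yields an \emph{almost} embedding, that is, an equivariant map which is an isomorphism for every invariant measure. For single homeomorphisms, Shi \cite{Shi} obtained a true embedding. Our first result does so for arbitrary groups, in the presence of comparison. Throughout, $G$ is a countably infinite group acting by homeomorphisms on a nonempty compact metrizable space $X$.

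\begin{theoremA}\label{thm:A}
Suppose that the action has comparison, and that either
\begin{enumerate}[label=\textup{(\alph*)}]
\item the action is minimal, or
\item $G$ is amenable and the action has the marker property.
\end{enumerate}
If $\ddim(X,G)<m/2$, then $\mathcal E_m(X,G)$ is a dense $G_\delta$ subset of $C(X,[0,1]^m)$.
\end{theoremA}

Case (b) contains the theorem of Gutman and Liu, because a free action with URPC has the marker property and satisfies $\ddim=\mdim$. Case (a) shows that for minimal actions three of their hypotheses can be discarded together: amenability, freeness and URP.\footnote{Mean dimension cannot be used in this generality. Let $\mathbb Z^2$ act through its first coordinate on a minimal $\mathbb Z$-system of mean dimension greater than $m$. This action is minimal, has comparison \cite{Nar22} and has mean dimension zero, but it does not embed into $([0,1]^m)^{\mathbb Z^2}$.} In particular, a minimal action with comparison embeds into some cubical shift if and only if its dynamical dimension is finite. The examples of \cite{LT} show that the strict bound $m/2$ cannot be relaxed.

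Our other two results keep the hypotheses of \cite{GL} and conclude more. For finite $T\subset G$, put
\[
 d_f^T(x,y):=\bigl|\{(t,i)\in T\times\{1,\dots,m\}: f_i(tx)\ne f_i(ty)\}\bigr|.
\]
For amenable $G$, let $\Delta_f(x,y)$ be the limit superior of $d_f^T(x,y)/|T|$ as $T$ becomes more and more invariant. This is the upper Banach density of the coordinates at which the two orbit names differ.

\begin{theoremA}\label{thm:B}
Let $G$ be amenable and let the action be free, with URPC and $\mdim(X,G)<m/2$. Then a comeagre set of $f\in C(X,[0,1]^m)$ satisfies
\[
 \Delta_f(x,y)\ge m-2\mdim(X,G)\qquad\text{for all }x\ne y.
\]
\end{theoremA}

Thus the generic embedding is an error-correcting code. The bound is optimal; see Remark~\ref{rem:sharp}.

Let $\mathcal Q=([0,1]^m)^G$. The group $\Aut(\mathcal Q)$ of equivariant homeomorphisms of $\mathcal Q$ acts on observables by $(\alpha\cdot f)^G=\alpha\circ f^G$.

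\begin{theoremA}\label{thm:C}
Under the hypotheses of Theorem~\ref{thm:B}, the group $\Aut(\mathcal Q)$ has a comeagre orbit in $C(X,[0,1]^m)$, and this orbit is contained in $\mathcal E_m(X,G)$. For $f$ in this orbit, every equivariant homeomorphism of $f^G(X)$ onto itself extends to an element of $\Aut(\mathcal Q)$.
\end{theoremA}

After existence \cite{Nar24} and genericity \cite{GL}, this gives uniqueness. It is a dynamical analogue of the unknotting of $Z$-sets in the Hilbert cube \cite{And}.

The proof of Theorem~\ref{thm:A} corrects an almost embedding. A minimax argument produces a single continuous decoder which, for all invariant measures at once, recovers most points approximately from their orbit names. If two distant points have the same name, the decoder fails on at least one of them. Hence one small closed set $A$ meets every such pair, and it remains to transmit additional information about the points of $A$.

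This is the purpose of Proposition~\ref{prop:channel}. Before the almost embedding is chosen, we reserve a small part of the space near a marker. Comparison later moves $A$ into the marker, and the missing data are written in the reserved part with an arbitrarily small amplitude. The same proposition, combined with towers, gives Theorem~\ref{thm:B}. The redundancy in Theorem~\ref{thm:B} then allows us to move one embedding towards another by shears, which gives Theorem~\ref{thm:C}.

Several ingredients come from earlier work. Moving a small set into a marker by comparison is Naryshkin's idea \cite{Nar24}. Making a marker recognizable in a finite window by a small perturbation is the key step of \cite{GL}. We carry it out with Kolmogorov--Ostrand covers, which were applied to embedding problems in \cite{Lev,Mey}, and need no semialgebraic geometry. Lemma~\ref{lem:almost} is a relative form of Meyerovitch's almost embedding theorem. The shears are an equivariant version of Klee's trick \cite{Kle}.

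The natural final statement for amenable groups would assume only $\ddim(X,G)<m/2$, and we do not prove it. Theorem~\ref{thm:A} reduces its minimal case to comparison. Glasner and Liu \cite{GlL} established comparison for all zero-dimensional actions of amenable groups. For nonamenable groups it can fail even in the minimal case \cite{BP}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:coord} constructs almost embeddings and their exceptional sets. In Section~\ref{sec:embed} we state the transmission proposition and deduce Theorems~\ref{thm:A} and~\ref{thm:B}. Theorem~\ref{thm:C} is proved in Section~\ref{sec:unique}, and the transmission proposition in Section~\ref{sec:channel}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
We fix a compatible metric $\rho$ on $X$ and write $[m]=\{1,\dots,m\}$. Euclidean spaces carry the maximum norm, and function spaces the uniform norm. We write $A\Subset B$ if $\overline A\subset B$. The group acts diagonally on $X\times X$, and on $(\mathbb R^m)^G$ by $(hz)_g=z_{gh}$. Put
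\[
 \cC:=C(X,[0,1]^m),\qquad \cCo:=C(X,(0,1)^m).
\]
The set $\cCo$ is dense in $\cC$ and open in $C(X,\mathbb R^m)$. Note that $d_f^T(gx,gy)=d_f^{Tg}(x,y)$.

For every $\eta>0$ there is an \textbf{$\eta$-embedding} $\psi:X\to\mathbb R^n$ for some $n$, that is, a continuous map with $\psi(x)\neq\psi(y)$ whenever $\rho(x,y)\ge\eta$. A partition of unity subordinate to a fine cover is an example.

\begin{lemma}\label{lem:stable}
Let $Z\subset X\times X$ be compact, let $\mathcal T$ be a family of finite subsets of $G$, and let $\gamma\ge0$. The set of $f$ such that every $(x,y)\in Z$ admits $T\in\mathcal T$ with $d_f^T(x,y)>\gamma|T|$ is open. In particular, so is the set of $f$ such that $f^G(x)\ne f^G(y)$ for all $(x,y)\in Z$.
\end{lemma}
\begin{proof}
For each $T$, the condition $d_f^T(x,y)>\gamma|T|$ is open in $(f,x,y)$. The claim follows from the compactness of $Z$.
\end{proof}

\subsection{Capacity}
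Let $\PG(X)$ be the set of invariant Borel probability measures; it may be empty. For a bounded Borel function $w\ge0$, put
\[
 \capa(w):=\sup_{\mu\in\PG(X)}\int w\,d\mu,
\]
with the convention $\sup\emptyset=0$. For a Borel set, $\capa(A):=\capa(\1_A)$. A point with infinite orbit has capacity zero.

A nonempty finite set $T\subset G$ is \textbf{$(K,\beta)$-invariant} if $|kT\triangle T|<\beta|T|$ for all $k$ in the finite set $K$. Right translates of such a set are again $(K,\beta)$-invariant.

\begin{lemma}\label{lem:cap}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If closed sets $A_k$ decrease to $A$, then $\capa(A_k)\to\capa(A)$. In particular, a closed set of capacity less than $b$ has a closed neighbourhood of capacity less than $b$.
\item Let $G$ be amenable, and let $w\ge0$ be upper semicontinuous with $\capa(w)<b$. Then $\sum_{t\in T}w(tx)<b|T|$ for all $x\in X$ and all sufficiently invariant $T$.
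\end{enumerate}
\end{lemma}
\begin{proof}
For (i), any weak$^*$ limit of measures with $\mu_k(A_k)\ge b$ gives mass at least $b$ to every $A_k$, and hence to $A$. Part (ii) follows in the same way from empirical measures; see \cite[Lemma~3.2]{GL}.
\end{proof}

\subsection{Markers, towers and comparison}
An open set $U$ is a \textbf{sweep-out set} if $MU=X$ for some finite $M\subset G$. By compactness, it then contains a sweep-out set $U'\Subset U$. The action has the \textbf{marker property} if, for every finite $L\subset G$, some sweep-out set $U$ has pairwise disjoint translates $gU$, $g\in L$.

For $A$ closed and $B$ open, $A\prec B$ means that there are open sets $V_1,\dots,V_l$ covering $A$ and elements $g_k\in G$ such that the sets $g_kV_k$ are pairwise disjoint and contained in $B$.

\begin{definition}[\cite{Ker}]
The action has \textbf{comparison} if $A\prec B$ holds for every closed $A$ and nonempty open $B$ such that $\mu(A)<\mu(B)$ for all $\mu\in\PG(X)$.
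\end{definition}

\begin{definition}[\cite{Niu}]
The action has \textbf{URP} if, for all $K$ and $\beta$, there are finitely many $(K,\beta)$-invariant sets $S_j$ and open sets $V_j$ such that the levels $sV_j$, $s\in S_j$, are all pairwise disjoint and $\capa(X\setminus\bigcup_jS_jV_j)<\beta$.
\end{definition}

A free action with URPC has the marker property \cite[Lemma~3.18]{Nar24}.

\subsection{Mean dimension and dynamical dimension}
For a finite cover $\mathcal V$, let $\ord_{\mathcal V}:=-1+\sum_{V\in\mathcal V}\1_V$. The dynamical dimension is\footnote{In \cite{Mey} the value is $-\infty$ when $\PG(X)=\emptyset$, whereas our convention gives $0$. This does not affect any statement.}
\[
 \ddim(X,G):=\sup_{\mathcal W}\inf_{\mathcal V}\capa(\ord_{\mathcal V}),
\]
where $\mathcal W$ ranges over finite open covers and $\mathcal V$ over finite open covers refining $\mathcal W$.

We need two facts about mean dimension. First, URP implies $\ddim(X,G)=\mdim(X,G)$ \cite[Theorem~9.2]{Mey}. Second, let $\mdim(X,G)<a$ and let $\mathcal W$ be a finite open cover. For every sufficiently invariant $S$, the cover $\bigvee_{s\in S}s^{-1}\mathcal W$ then has a finite open refinement $\mathcal V$ with $\ord_{\mathcal V}<a|S|$ everywhere \cite{LW}.

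We also use the following form of the Kolmogorov--Ostrand lemma.

\begin{lemma}[{\cite[Section~2]{Mey}}]\label{lem:ostrand}
Let $\mathcal V$ be a finite open cover of $X$ and let $k\ge1$. There are finite families $\mathcal K_1,\dots,\mathcal K_k$, each consisting of pairwise disjoint closed subsets of members of $\mathcal V$, such that
\[
 \bigl|\{i: x\notin\textstyle\bigcup\mathcal K_i\}\bigr|\le\ord_{\mathcal V}(x)\qquad(x\in X).
\]
\end{lemma}

\section{Locally constant coordinates and exceptional sets}\label{sec:coord}

In this section the group and the action are arbitrary.

\begin{lemma}\label{lem:flatten}
Let $f\in C(X,\mathbb R^m)$, let $E\subset X$ be closed, and let $\varepsilon>0$. For each $i\in[m]$, let $\mathcal K_i$ be a finite family of pairwise disjoint closed subsets of $X\setminus E$, on each of which $f$ has oscillation less than $\varepsilon$. Then there is a continuous $\tilde f$ with $\|\tilde f-f\|<\varepsilon$ and $\tilde f|_E=f|_E$ such that $\tilde f_i$ takes distinct constant values on the members of $\mathcal K_i$.
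\end{lemma}
\begin{proof}
Choose distinct numbers $c_K$, $K\in\mathcal K_i$, with $|c_K-f_i|<\varepsilon$ on $K$. Apply the Tietze theorem to the function that equals $c_K-f_i$ on each $K$ and vanishes on $E$, and add the extension to $f_i$.
\end{proof}

\begin{lemma}\label{lem:plateau}
Let $\ddim(X,G)<a$, $f\in\cCo$ and $\varepsilon,\eta>0$. There exist $\tilde f\in\cCo$ with $\|\tilde f-f\|<\varepsilon$, closed sets $C_1,\dots,C_m$, and an upper semicontinuous function $w$ with $\capa(w)<a$, such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $|\{i:x\notin C_i\}|\le w(x)$ for every $x$;
\item $\tilde f_i(C_i)$ is finite;
\item if $x,y\in C_i$ and $\tilde f_i(x)=\tilde f_i(y)$, then $\rho(x,y)<\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the $\varepsilon$-ball about $f$ lies in $\cCo$. Choose a finite open cover $\mathcal V=(V_j)$ with $\capa(\ord_{\mathcal V})<a$, by sets of diameter less than $\eta$ on which $f$ has oscillation less than $\varepsilon$. Shrink it to an open cover by sets $V_j'\Subset V_j$, and put $w=-1+\sum_j\1_{\overline{V_j'}}$. Apply Lemma~\ref{lem:ostrand} to $(V_j')$ with $k=m$, set $C_i=\bigcup\mathcal K_i$, and apply Lemma~\ref{lem:flatten} with $E=\emptyset$.
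\end{proof}

Let $R_f:=\{(x,y):f^G(x)=f^G(y)\}$. We call $f$ \textbf{almost injective} if every invariant probability measure on $R_f$ is carried by the diagonal.

\begin{lemma}\label{lem:almost}
Let $f_1\in\cCo$, and let $E$ be closed with
\[
 2m\capa(E)<m-2\ddim(X,G).
\]
Then the almost injective maps are dense in $\mathcal X:=\{f\in\cCo:f|_E=f_1|_E\}$.
\end{lemma}
\begin{proof}
Choose $a>\ddim(X,G)$ and an open set $E'\supset E$ such that
\[
 c:=m-2a-2m\capa(E')>0.
\]
Let $\mathcal G_k$ be the set of $f\in\mathcal X$ such that $\nu\{\rho<1/k\}>c/m$ for every invariant probability measure $\nu$ on $R_f$.

The set $\mathcal G_k$ is open. Indeed, let $f^{(l)}\to f$, and let $\nu_l$ be a measure on $R_{f^{(l)}}$ violating the inequality. Any weak$^*$ limit of the $\nu_l$ is carried by $R_f$. It also violates the inequality, because $\{\rho<1/k\}$ is open.

To prove density, apply Lemma~\ref{lem:plateau} to $f\in\mathcal X$ with $\eta=1/k$. Put $f'=\chi f+(1-\chi)\tilde f$, where $\chi\in C(X,[0,1])$ equals $1$ on $E$ and $0$ outside $E'$. An invariant probability measure $\nu$ on $R_{f'}$ has invariant marginals, so
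\[
 \int\bigl|\{i:x,y\in C_i\setminus E'\}\bigr|\,d\nu(x,y)
 \ge m-2\capa(w)-2m\capa(E')>c.
\]
On $R_{f'}$, the integrand is at most $m\1_{\{\rho<1/k\}}$. Hence $f'\in\mathcal G_k$.

Since $\mathcal X$ is a Baire space, $\bigcap_k\mathcal G_k$ is dense. For $f$ in this intersection, every invariant probability measure on $R_f$ gives the diagonal mass at least $c/m$. If one of them charged the complement of the diagonal, its normalized restriction to that complement would contradict this bound.
\end{proof}

The next lemma replaces a statement about pairs by a statement about single points.

\begin{lemma}\label{lem:exceptional}
Let $f\in\cC$ be almost injective and let $\eta,\delta>0$. There is a closed set $A\subset X$ with $\capa(A)<\delta$ such that
\[
 (x,y)\in R_f,\quad \rho(x,y)\ge\eta
 \quad\Longrightarrow\quad x\in\inte A\ \text{ or }\ y\in\inte A.
\]
\end{lemma}
\begin{proof}
If $\PG(X)=\emptyset$, take $A=X$. Otherwise, fix an $\eta$-embedding $\psi:X\to\mathbb R^n$, and choose $r>0$ such that $\|\psi(x)-\psi(y)\|\ge3r$ whenever $\rho(x,y)\ge\eta$. For $D\in C(\mathcal Q,\mathbb R^n)$, put
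\[
 e_D(x):=\|\psi(x)-D(f^G(x))\|.
\]

Let $\mu\in\PG(X)$. Its relatively independent self-joining over $f^G$ is an invariant measure on $R_f$, so it is carried by the diagonal. The conditional measures of $\mu$ over $f^G$ are therefore point masses. Thus $\psi$ agrees $\mu$-almost everywhere with a bounded Borel function of $f^G$. Approximating that function in $L^1$, we find a continuous $D$ with $\int e_D\,d\mu<r\delta$.

By compactness of $\PG(X)$, there are $D_1,\dots,D_k$ such that the compact convex set
\[
 \Bigl\{\Bigl(\int e_{D_j}\,d\mu\Bigr)_{j=1}^k:\mu\in\PG(X)\Bigr\}
\]
is disjoint from $[r\delta,\infty)^k$. A strictly separating functional can be normalized to a probability vector $(p_j)$, and then $\capa(\sum_jp_je_{D_j})<r\delta$. For $D=\sum_jp_jD_j$, convexity of the norm gives $\capa(e_D)<r\delta$.

The set $A=\{e_D\ge r\}$ consequently has capacity less than $\delta$. If $(x,y)\in R_f$ and $\rho(x,y)\ge\eta$, then $e_D(x)+e_D(y)\ge3r$, so one of the two terms exceeds $r$.
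\end{proof}

\section{Transmission and generic embeddings}\label{sec:embed}

\subsection{Transmission from a small set}
In the following proposition, $\delta$ is fixed before $f$ and $A$, and the final perturbation is arbitrarily small. Both features are essential.

\begin{proposition}\label{prop:channel}
Suppose that the action has comparison, and that either
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $X$ is infinite, the action is minimal, and $\gamma=0$; or
\item $G$ is amenable, the action has the marker property, and $0\le\gamma<m-2\ddim(X,G)$.
\end{enumerate}
Let $f_0\in\cCo$, $\varepsilon,\theta>0$ and $n\ge1$. Then there exist $f_*\in\cCo$ with $\|f_*-f_0\|<\varepsilon$, a nonempty finite set $F\subset G$, a closed set $E$ with $\capa(E)<\theta$, and $\delta>0$, with the following property.

Let $f\in\cCo$ satisfy $f|_E=f_*|_E$ and $\|f-f_*\|<\delta$. Let $A$ be closed with $\capa(A)<\delta$, and let $h\in C(X,\mathbb R^n)$. Then there are $q\in\cCo$ arbitrarily close to $f$ such that, for all $x\in A$ and $y\in X$,
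\begin{equation}\label{eq:transmit}
 d_q^{Fg}(x,y)\le\gamma|F|\ \text{ for all }g\in G
 \quad\Longrightarrow\quad h(x)=h(y).
\end{equation}
In case \textup{(b)}, $F$ can be chosen as invariant as desired.
\end{proposition}

The proof is postponed to Section~\ref{sec:channel}.

\subsection{Embedding without towers}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $X$ is finite, the assertion is clear. Otherwise, by Lemma~\ref{lem:stable} and the Baire category theorem, it suffices to prove the following. Given $f_0\in\cCo$ and $\varepsilon,\eta>0$, there is $q\in\cC$ with $\|q-f_0\|<\varepsilon$ such that $q^G(x)\ne q^G(y)$ whenever $\rho(x,y)\ge\eta$.

Fix an $\eta$-embedding $h:X\to\mathbb R^n$, and choose $\theta>0$ with $2m\theta<m-2\ddim(X,G)$. Proposition~\ref{prop:channel}, with $\gamma=0$, provides $f_*$, $E$ and $\delta$. By Lemma~\ref{lem:almost}, there is an almost injective $f\in\cCo$ with
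\[
 f|_E=f_*|_E,\qquad\|f-f_*\|<\delta,\qquad\|f-f_0\|<\varepsilon.
\]
Let $A$ be given by Lemma~\ref{lem:exceptional}. Then $f^G$ separates every pair in the compact set
\[
 Z:=\{(x,y):\rho(x,y)\ge\eta,\ x,y\notin\inte A\}.
\]
Choose $q$ satisfying \eqref{eq:transmit} so close to $f$ that $\|q-f_0\|<\varepsilon$ and, by Lemma~\ref{lem:stable}, $q^G$ still separates every pair in $Z$.

Suppose that $q^G(x)=q^G(y)$ and $\rho(x,y)\ge\eta$. Then $(x,y)\notin Z$, so we may assume that $x\in A$. Now \eqref{eq:transmit} gives $h(x)=h(y)$, a contradiction.
\end{proof}

\subsection{The distance between orbit names}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix $\eta>0$ and $0\le\gamma<m-2\mdim(X,G)$, and let $\mathcal T$ be the family of $(K,\beta)$-invariant sets for some $K$ and $\beta$. Consider the set of $q\in\cC$ such that
\begin{equation}\label{eq:distance}
 \rho(x,y)\ge\eta\quad\Longrightarrow\quad
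 d_q^T(x,y)>\gamma|T|\ \text{ for some }T\in\mathcal T.
\end{equation}
It is open by Lemma~\ref{lem:stable}, and we show that it is dense. The theorem then follows by intersecting along a sequence with $\eta,\beta\downarrow0$, $K\uparrow G$ and $\gamma\uparrow m-2\mdim(X,G)$.

Let $f_0\in\cCo$ and $\varepsilon>0$. Choose $a>\mdim(X,G)$ and $\theta>0$ with $m-2a-2m\theta>\gamma$, and fix an $\eta$-embedding $\psi:X\to\mathbb R^{n_0}$. Apply Proposition~\ref{prop:channel}(b) with $n=n_0+2$ to obtain $f_*$, $E$, $\delta$ and $F\in\mathcal T$. We may assume that $\delta<\varepsilon-\|f_*-f_0\|$. Choose an open set $E'\supset E$ with $\capa(\overline{E'})<\theta$. Let $\mathcal W$ be a finite open cover by sets of diameter less than $\eta$ on which $f_*$ has oscillation less than $\delta$.

By URP, there are towers $(S_j,V_j)$ whose remainder has capacity less than $\delta/2$, with shapes so invariant that:
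\begin{itemize}[leftmargin=*]
\item $S_j\in\mathcal T$ and $|S_j|>2/\delta$;
\item $|\{s\in S_j:sx\in E'\}|<\theta|S_j|$ for every $x$;
\item $\bigvee_{s\in S_j}s^{-1}\mathcal W$ has a finite open refinement $\mathcal V_j$ with $\ord_{\mathcal V_j}<a|S_j|$.
\end{itemize}
By Lemma~\ref{lem:cap}(i), there are open sets $V_j'\Subset V_j$ such that $R:=X\setminus\bigcup_jS_jV_j'$ still has capacity less than $\delta/2$. Choose $\lambda_j\in C(X,[0,1])$ equal to $1$ on $\overline{V_j'}$ and with support $Y_j\subset V_j$. Put
\[
 A:=R\cup\bigcup_j\overline{V_j'},\qquad
 h:=\Bigl(\psi,\ \sum_j\lambda_j,\ \sum_jj\lambda_j\Bigr).
\]
Since $|S_j|>2/\delta$ for all $j$, we have $\capa(A)<\delta$.

Apply Lemma~\ref{lem:ostrand} to $\mathcal V_j$ to obtain families $\mathcal K_{j,s,i}$ indexed by $(s,i)\in S_j\times[m]$. For fixed $i$, the sets
\[
 s(C\cap Y_j)\setminus E'\qquad(s\in S_j,\ C\in\mathcal K_{j,s,i}),
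\]
taken over all $j$, are closed and pairwise disjoint, and each lies in a member of $\mathcal W$. By Lemma~\ref{lem:flatten}, there is $f$ with $\|f-f_*\|<\delta$ and $f|_E=f_*|_E$ whose $i$th coordinate takes distinct constant values on these sets. Taking $\delta$ small at the outset, we have $f\in\cCo$.

Let $Z_j$ be the compact set of $(x,y)\in Y_j\times Y_j$ with $\max_{s\in S_j}\rho(sx,sy)\ge\eta$. The two points of such a pair never lie in the same member of $\mathcal K_{j,s,i}$. Hence $f_i(sx)\ne f_i(sy)$ whenever $x,y\in\bigcup\mathcal K_{j,s,i}$ and $sx,sy\notin E'$. It follows that
\begin{equation}\label{eq:tower}
 d_f^{S_j}(x,y)>(m-2a-2m\theta)|S_j|>\gamma|S_j|\qquad((x,y)\in Z_j).
\end{equation}
Choose $q$ satisfying \eqref{eq:transmit} so close to $f$ that $\|q-f_0\|<\varepsilon$ and \eqref{eq:tower} holds for $q$.

Suppose that $(x,y)$ violates \eqref{eq:distance}. Since $\mathcal T$ is closed under right translation, $d_q^T(gx,gy)\le\gamma|T|$ for all $g\in G$ and $T\in\mathcal T$. If $x\in R$, then \eqref{eq:transmit} gives $\psi(x)=\psi(y)$, which is impossible. Otherwise $x'=s^{-1}x$ lies in $V_j'$ for some $j$ and $s\in S_j$. Put $y'=s^{-1}y$. Then $h(x')=h(y')$, and the last two coordinates of $h$ force $y'\in Y_j$. Thus $(x',y')\in Z_j$, contrary to \eqref{eq:tower}.
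\end{proof}

\begin{remark}\label{rem:sharp}
For $1\le k<m$, there is a minimal $\mathbb Z$-system of mean dimension $k/2$ that does not embed into $([0,1]^k)^{\mathbb Z}$ \cite{LT}. It is free and has URPC \cite[Corollary~E]{Nar24}. For \emph{every} $f\in\cC$, the first $k$ coordinates of $f$ give the same orbit name to some pair $x\ne y$. Hence $\Delta_f(x,y)\le m-k=m-2\mdim(X,\mathbb Z)$.
\end{remark}

\section{Shears and uniqueness of the generic embedding}\label{sec:unique}

We keep the hypotheses of Theorem~\ref{thm:B}. With the topology of uniform convergence, $\Gamma:=\Aut(\mathcal Q)$ is a Polish group acting continuously on $\cC$. The quantity
\[
 |\alpha|:=\sup_{z\in\mathcal Q}\|\alpha(z)_e-z_e\|
\]
is subadditive. By equivariance, the sets $\{|\alpha|<r\}$ form a neighbourhood base at the identity.

Let $\mathcal G\subset\cCo$ be a comeagre set on which the conclusion of Theorem~\ref{thm:B} holds, and let $\Omega:=\cCo\cap\mathcal E_m(X,G)$. All orbits are infinite. By Lemma~\ref{lem:cap}(i), there is therefore an open cover $O_1,\dots,O_J$ of $X$ with
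\[
 2m\capa(\overline{O_j})<m-2\mdim(X,G).
\]
By Lemma~\ref{lem:cap}(ii), for every $f\in\mathcal G$, every $j$ and all $x\ne y$,
\begin{equation}\label{eq:erasure}
 f(gx)\ne f(gy)\quad\text{for some $g$ with }gx,gy\notin O_j.
\end{equation}
Fix a partition of unity $(\chi_j)$ with $K_j:=\supp\chi_j\subset O_j$.

\subsection{Realizing a local change by a shear}
\begin{lemma}\label{lem:shear}
For every $f_0\in\Omega$ there is $r_0>0$ with the following property. Let $f\in\mathcal G$ satisfy $\|f-f_0\|<r_0$. Let $\varphi\in C(X,[0,r_0))$ be supported in some $K_j$, and let $v\in\mathbb R^m$ have norm one. Then for every $\varepsilon>0$ there is $\alpha\in\Gamma$ with
\[
 |\alpha|\le\|\varphi\|,\qquad\|\alpha\cdot f-(f+\varphi v)\|\le\varepsilon.
\]
\end{lemma}
\begin{proof}
It suffices to treat a fixed $j$. Choose an open set $O'$ with $K_j\subset O'\Subset O_j$, and $\kappa\in C(X,[0,1])$ equal to $0$ on $O'$ and to $1$ outside $O_j$. Since $f_0^G$ is injective, there are a finite set $W_0\ni e$ and $r_0>0$ such that
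\begin{equation}\label{eq:coarse}
 \max_{w\in W_0}\|f_0(wx)-f_0(wy)\|>7r_0\qquad(x\in K_j,\ y\notin O').
\end{equation}
Decreasing $r_0$, we may assume that the $4r_0$-neighbourhood of $f_0(X)$ lies in $[0,1]^m$.

For a finite set $W\ni e$, a number $\Lambda>0$, and points $x\in X$ and $z\in(\mathbb R^m)^G$, put
\begin{align*}
 P(x,z)&:=\varphi(x)-\Lambda\max_{g\in W}\kappa(gx)\|z_g-f(gx)\|
   -\tfrac12\max_{g\in W_0W}\|z_g-f(gx)\|,\\
 \Phi(z)&:=\max\Bigl\{0,\ \max_{x\in X}P(x,z)\Bigr\}.
\end{align*}
The compact set $\{(x,y):\varphi(x)\ge\varphi(y)+\varepsilon\}$ misses the diagonal. By \eqref{eq:erasure}, we can choose $W$ and $\Lambda$ so that $P(x,f^G(y))\le0$ on this set. Then $\varphi\le\Phi\circ f^G\le\varphi+\varepsilon$. Define a continuous equivariant self-map of $(\mathbb R^m)^G$ by
\[
 \alpha(z)_g:=z_g+\Phi(gz)v.
\]
Since $0\le\Phi\le\|\varphi\|$, both required estimates hold. It remains to show that $\alpha$ restricts to a bijection of $\mathcal Q$. We shall use the implication
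\begin{equation}\label{eq:witness}
 P(x,z)>0\ \Longrightarrow\ x\in K_j\ \text{ and }\ \|z_g-f(gx)\|<2r_0\ \text{ for }g\in W_0W.
\end{equation}

If $\Phi(gz)>0$, then by \eqref{eq:witness} both $z_g$ and $\alpha(z)_g$ are within $4r_0$ of $f_0(X)$. Hence $z\in\mathcal Q$ if and only if $\alpha(z)\in\mathcal Q$. Given $z\in\mathcal Q$, the map
\[
 t\longmapsto\bigl(\Phi(g(z-tv))\bigr)_{g\in G}
\]
has a fixed point $t\in[0,r_0]^G$ by the Schauder--Tychonoff theorem. Then $\alpha(z-tv)=z$, so $\alpha(\mathcal Q)=\mathcal Q$.

Now let $\alpha(z)=\alpha(z')$, and put $D:=\sup_g\|z_g-z'_g\|\le r_0$. Suppose that $P(x,z)>0$ and that $z_g\ne z_g'$ for some $g\in W$. Then $\Phi(gz)>0$ or $\Phi(gz')>0$. In either case, \eqref{eq:witness} gives $x'\in K_j$ with $\|z_{wg}-f(wx')\|<3r_0$ for all $w\in W_0$. We also have $\|z_{wg}-f(wgx)\|<2r_0$. Therefore
\[
 \|f_0(wx')-f_0(wgx)\|<7r_0\qquad(w\in W_0).
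\]
By \eqref{eq:coarse}, $gx\in O'$, so $\kappa(gx)=0$.

Thus, whenever $P(x,z)>0$, the term containing $\Lambda$ is the same for $z$ and $z'$, and $P(x,z')\ge P(x,z)-D/2$. By symmetry, $|\Phi(z)-\Phi(z')|\le D/2$. The same bound holds for all translates of $(z,z')$. Hence $D\le D/2$, and $z=z'$.
\end{proof}

\subsection{Local and global transitivity}
\begin{lemma}\label{lem:local}
Let $f_0\in\Omega$ and $r>0$. Every sufficiently small open ball $\mathcal U$ about $f_0$ has the following property: for all nonempty open $\mathcal U_1,\mathcal U_2\subset\mathcal U$, there is $\alpha\in\Gamma$ with $|\alpha|<r$ and $\alpha\mathcal U_1\cap\mathcal U_2\ne\emptyset$.
\end{lemma}
\begin{proof}
Let $\mathcal U$ have radius $s$, where $2s<r_0$ and $4mJs<r$. Pick $f\in\mathcal U_1$ and $f'\in\mathcal U_2$. Write $f'-f$ as the sum of the $2mJ$ terms $\pm\chi_j(f_i'-f_i)^{\pm}e_i$, where $(e_i)$ is the standard basis. Let $u_k$ be $f$ plus the first $k$ terms. Each $u_k$ lies coordinatewise between $f$ and $f'$, so $u_k\in\mathcal U$.

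We claim that $u_k$ lies in the closure of the open set $\mathcal N_k:=\bigcup_{|\alpha|\le2sk}\alpha\mathcal U_1$. This is clear for $k=0$. If it holds for $k$, approximate $u_k$ by members of $\mathcal G\cap\mathcal N_k$, and apply Lemma~\ref{lem:shear} to them with the next term. This gives the claim for $k+1$. For $k=2mJ$, we conclude that $\mathcal N_k$ meets $\mathcal U_2$.
\end{proof}

\begin{lemma}\label{lem:global}
For every nonempty open $\mathcal U_1\subset\cC$, the set $\Gamma\mathcal U_1$ is dense in $\cC$.
\end{lemma}
\begin{proof}
Let $\mathcal Z$ be the closure of $\Gamma\mathcal U_1$; then $\mathcal G\cap\mathcal Z$ is dense in $\mathcal Z$. By Lemma~\ref{lem:local}, $\mathcal Z$ contains a ball about each point of $\mathcal Z\cap\Omega$. Hence $\mathcal Z\cap\Omega$ is clopen in $\Omega$.

Let $u\in\mathcal G\cap\mathcal Z$, and let $\xi\in C(X,\mathbb R^m)$ be supported in some $K_j$, with $u+\xi\in\cCo$. By \eqref{eq:erasure}, the segment from $u$ to $u+\xi$ lies in $\Omega$. Therefore $u+\xi\in\mathcal Z$. By approximation, the same conclusion holds for all $u\in\mathcal Z\cap\cCo$.

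Now take $f\in\mathcal Z\cap\cCo$ and any $f'\in\cCo$. Adding the terms $\chi_j(f'-f)$ to $f$ one at a time shows that $f'\in\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We use Rosendal's criterion \cite[Proposition~3.2]{BMT}. A continuous, topologically transitive action of a Polish group on a Polish space has a comeagre orbit if the following holds: for each identity neighbourhood $V$, every nonempty open set contains a nonempty open set $\mathcal U$ such that $V\mathcal U_1\cap\mathcal U_2\ne\emptyset$ for all nonempty open $\mathcal U_1,\mathcal U_2\subset\mathcal U$.

Since $\Omega$ is dense, Lemmas~\ref{lem:local} and~\ref{lem:global} verify these hypotheses. The comeagre orbit meets $\mathcal G$, so it consists of embeddings.

Let $\sigma$ be an equivariant homeomorphism of $X$. The homeomorphism $f\mapsto f\circ\sigma$ of $\cC$ commutes with $\Gamma$, so it preserves the unique comeagre orbit. For $f$ in that orbit, there is thus $\alpha\in\Gamma$ with $\alpha\circ f^G=f^G\circ\sigma$.
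\end{proof}

\section{Proof of Proposition~\ref{prop:channel}}\label{sec:channel}

\subsection{Choice of the window and the marker}
We first find a window in which a point of the marker and an arbitrary second point share many locally constant coordinates. In the minimal case, this requires no assumption on dimension.

\begin{lemma}\label{lem:window}
Assume \textup{(a)} or \textup{(b)} of Proposition~\ref{prop:channel}. Let $f_0\in\cCo$, $\varepsilon,\theta>0$ and $N\ge1$. There exist $\tilde f\in\cCo$ with $\|\tilde f-f_0\|<\varepsilon$, closed sets $C_i$ with $\tilde f_i(C_i)$ finite, a finite set $F$, and a sweep-out set $U$, such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item each $g\in L:=F^{-1}FF^{-1}F$ either fixes $U$ pointwise or satisfies $gU\cap U=\emptyset$;
\item $\capa(FU)<\theta$;
\item for all $x\in U$, $y\in X$ and $\Sigma\subset F\times[m]$ with $|\Sigma|\le\gamma|F|$, there are $N$ pairs $(t,i)\in(F\times[m])\setminus\Sigma$ with $tx,ty\in C_i$ and with pairwise distinct levels $tU$.
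\end{enumerate}
In case \textup{(b)}, $F$ can be chosen as invariant as desired.
\end{lemma}
\begin{proof}
\emph{Case} (a). After a small perturbation, $f_0$ is constant on a neighbourhood of $\overline V$ for some nonempty open $V$. By minimality, $M^{-1}V=X$ for some finite $M$. By the Baire category theorem, there is a point $x_0$ that lies on the boundary of none of the closed sets $\{x:gx=x\}$, $g\in G$. Its orbit is infinite. Choose a set $F_0\subset G$ of size $N|M|$ on which $t\mapsto tx_0$ is injective, and put $F=MF_0$.

Perturbing near the finitely many points of $Fx_0\setminus\overline V$, we obtain $\tilde f$ that is locally constant on a neighbourhood of $\overline V\cup Fx_0$. Let $U$ be a small open neighbourhood of $x_0$. It is a sweep-out set by minimality. It satisfies (i) by the choice of $x_0$, and (ii) by Lemma~\ref{lem:cap}(i). Moreover, $\tilde f$ takes finitely many values on $C_i:=\overline V\cup F\overline U$.

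Given $y$, each $t_0\in F_0$ admits $g\in M$ with $gt_0y\in V$. A single $g$ works for at least $N$ elements $t_0$. The corresponding points $gt_0x_0$ are distinct, so by (i) the levels $gt_0U$ are distinct. Since $\Sigma=\emptyset$ in this case, the pairs $(gt_0,1)$ satisfy (iii).

\emph{Case} (b). Choose $a>\ddim(X,G)$ with $m-2a-\gamma>0$, and take $\tilde f$, $C_i$ and $w$ from Lemma~\ref{lem:plateau}. Let $F$ be so invariant that
\[
 \sum_{t\in F}w(tx)<a|F|\quad(x\in X),\qquad (m-2a-\gamma)|F|\ge mN.
\]
Apply the marker property to a finite set that contains $L$ and has more than $|F|/\theta$ elements. The resulting $U$ satisfies (i) and (ii), and its levels $tU$, $t\in F$, are distinct. For any $x$ and $y$, more than $(m-2a)|F|$ pairs $(t,i)$ satisfy $tx,ty\in C_i$. At least $mN$ of them lie outside $\Sigma$, which gives (iii).
\end{proof}

\subsection{Recognition of the marker and transmission of the data}
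\begin{proof}[Proof of Proposition~\ref{prop:channel}]
Apply Lemma~\ref{lem:window} with $N=n+3$. By (i), if $t,t'\in F$ and $tU$ meets $t'U$, then $t$ and $t'$ agree on $U$. Assign primes $p(t)$, $t\in F$, so that $p(t)=p(t')$ exactly when $tU=t'U$. For $s\in C(X,\mathbb R^N)$ with support in $U$, define a continuous function $\Theta s:X\to\mathbb R$ by
\[
 (\Theta s)(tu):=\sum_{k=1}^Np(t)^ks_k(u)\qquad(t\in F,\ u\in U),
\]
and $\Theta s=0$ outside $FU$. Let $\mathbf e=(1,\dots,1)\in\mathbb R^m$.

Choose $b>0$ such that, for each $i$, distinct values in $\tilde f_i(C_i)$ differ by more than $2b$. If $\|\Theta s\|<b$ and $z,z'\in C_i$, then
\begin{equation}\label{eq:read}
 \tilde f_i(z)+\Theta s(z)=\tilde f_i(z')+\Theta s(z')
 \quad\Longrightarrow\quad\Theta s(z)=\Theta s(z').
\end{equation}

Choose sweep-out sets $B\Subset O\Subset U$, and $\lambda\in C(X,[0,1])$ equal to $1$ on $\overline B$ and with support in $O$. Put
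\[
 E:=F\overline O,\qquad f_*:=\tilde f+\Theta(\tau\lambda,0)\,\mathbf e,
\]
where $\tau>0$ is so small that $\|\Theta(\tau\lambda,0)\|<b$, $f_*\in\cCo$ and $\|f_*-f_0\|<\varepsilon$. By (ii), $\capa(E)<\theta$.

We claim that
\begin{equation}\label{eq:recognize}
 d_{f_*}^F(x,y)>\gamma|F|\qquad(x\in\overline B,\ y\notin O).
\end{equation}
Suppose that this fails for $(x,y)$, and apply (iii) with $\Sigma$ the set of pairs at which the two names differ. By \eqref{eq:read}, there are $t_1,t_2\in F$ with $p(t_1)\ne p(t_2)$ such that $\Theta(\tau\lambda,0)$ takes the value $\tau p(t_k)>0$ at $t_ky$. Hence $t_ky=t_k'u_k$ for some $t_k'\in F$ and $u_k\in U$, and
\[
 p(t_k)=p(t_k')\lambda(u_k)\qquad(k=1,2).
\]
The element $(t_2')^{-1}t_2t_1^{-1}t_1'\in L$ maps $u_1$ to $u_2$, so $u_1=u_2$ by (i). Consequently
\[
 p(t_1)p(t_2')=p(t_2)p(t_1').
\]
By unique factorization, $p(t_1')=p(t_1)$. Then $t_1'$ agrees with $t_1$ on $U$, so $y=u_1$ and $\lambda(y)=1$. This contradicts $y\notin O$ and proves \eqref{eq:recognize}.

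By Lemma~\ref{lem:stable}, there is $\delta>0$ such that \eqref{eq:recognize} holds for every observable within $\delta$ of $f_*$. Since $B$ is a sweep-out set, we may also assume that $\mu(B)\ge\delta$ for all $\mu\in\PG(X)$.

Now let $f$, $A$ and $h$ be as in the statement. By comparison, there are open sets $V_1,\dots,V_l$ covering $A$ whose translates $g_kV_k$ are pairwise disjoint subsets of $B$. Choose $\lambda_k\in C(X,[0,1])$ with support in $V_k$ such that $\sum_k\lambda_k>0$ on $A$. Define $\sigma\in C(X,\mathbb R^{n+2})$ by
\[
 \sigma(g_kz):=\lambda_k(z)\,(1,k,h(z))\qquad(z\in V_k),
\]
and $\sigma=0$ elsewhere. If $\lambda_k(x)>0$ and $\sigma(g_kx)=\sigma(g_ky)$, then the first two coordinates show that $y\in V_k$ and $\lambda_k(y)=\lambda_k(x)$. The remaining coordinates then give $h(x)=h(y)$.

For $\tau'>0$, put
\[
 s:=(\tau\lambda,\tau'\sigma),\qquad q:=f+\Theta(0,\tau'\sigma)\,\mathbf e.
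\]
Then $q\to f$ as $\tau'\to0$. For small $\tau'$ we have $q\in\cCo$, $\|q-f_*\|<\delta$ and $\|\Theta s\|<b$. Since $f=f_*$ on $E$, we also have $q=\tilde f+(\Theta s)\mathbf e$ on $E$.

Let $x\in A$ and $y\in X$ satisfy the hypothesis of \eqref{eq:transmit}. Choose $k$ with $\lambda_k(x)>0$, and put $x'=g_kx\in B$ and $y'=g_ky$. Then $d_q^F(x',y')\le\gamma|F|$, so \eqref{eq:recognize} for $q$ gives $y'\in O$. Thus $Fx'$ and $Fy'$ both lie in $E$. By (iii) and \eqref{eq:read},
\[
 \sum_{j=1}^Np(t)^j\bigl(s_j(x')-s_j(y')\bigr)=0
\]
for $N$ distinct primes $p(t)$. This is a nonsingular Vandermonde system, so $s(x')=s(y')$. In particular $\sigma(g_kx)=\sigma(g_ky)$, and hence $h(x)=h(y)$.
\end{proof}

\begin{thebibliography}{BMT17}

\bibitem[And67]{And} R.~D. Anderson, \emph{On topological infinite deficiency}, Michigan Math. J. \textbf{14} (1967), 365--383.

\bibitem[Aus88]{Aus} J.~Auslander, \emph{Minimal flows and their extensions}, North-Holland, 1988.

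\bibitem[BMT17]{BMT} I.~Ben Yaacov, J.~Melleray and T.~Tsankov, \emph{Metrizable universal minimal flows of Polish groups have a comeagre orbit}, Geom. Funct. Anal. \textbf{27} (2017), 67--77.

\bibitem[BP26]{BP} P.~Boldrini and A.~Prasad, \emph{Topologically free minimal actions without dynamical comparison}, arXiv:2607.01896.

\bibitem[GlL26]{GlL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem[Gro99]{Gro} M.~Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps.~I}, Math. Phys. Anal. Geom. \textbf{2} (1999), 323--415.

\bibitem[GuL26]{GL} Y.~Gutman and C.~Liu, \emph{Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison}, arXiv:2609.31735.

\bibitem[GQT19]{GQT} Y.~Gutman, Y.~Qiao and M.~Tsukamoto, \emph{Application of signal analysis to the embedding problem of $\mathbb Z^k$-actions}, Geom. Funct. Anal. \textbf{29} (2019), 1440--1502.

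\bibitem[GT20]{GT} Y.~Gutman and M.~Tsukamoto, \emph{Embedding minimal dynamical systems into Hilbert cubes}, Invent. Math. \textbf{221} (2020), 113--166.

\bibitem[Ker20]{Ker} D.~Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. \textbf{22} (2020), 3697--3745.

\bibitem[Kle55]{Kle} V.~L. Klee, \emph{Some topological properties of convex sets}, Trans. Amer. Math. Soc. \textbf{78} (1955), 30--45.

\bibitem[Lev23]{Lev} M.~Levin, \emph{Finite-to-one equivariant maps and mean dimension}, preprint, 2023.

\bibitem[Lin99]{Lin} E.~Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{89} (1999), 227--262.

\bibitem[LT14]{LT} E.~Lindenstrauss and M.~Tsukamoto, \emph{Mean dimension and an embedding problem: an example}, Israel J. Math. \textbf{199} (2014), 573--584.

\bibitem[LW00]{LW} E.~Lindenstrauss and B.~Weiss, \emph{Mean topological dimension}, Israel J. Math. \textbf{115} (2000), 1--24.

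\bibitem[Mey26]{Mey} T.~Meyerovitch, \emph{A new notion of dimension for dynamical systems and shift embeddability}, arXiv:2601.13161.

\bibitem[Nar22]{Nar22} P.~Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. \textbf{406} (2022), 108519.

\bibitem[Nar24]{Nar24} P.~Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift embeddability}, preprint, 2024.

\bibitem[Niu22]{Niu} Z.~Niu, \emph{Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous $C^*$-algebras}, J. Anal. Math. \textbf{146} (2022), 595--672.

\bibitem[Shi26]{Shi} R.~Shi, \emph{A sharp embedding theorem for topological dynamical systems}, arXiv:2609.05664.

\end{thebibliography}

\end{document}
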